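\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,bm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}{Algorithm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
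\newcommand{\bz}{\mathbf{z}}
\newcommand{\bmu}{\bm{\mu}}
\newcommand{\bbeta}{\bm{\beta}}
\newcommand{\bom}{\bm{\omega}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Wit}{Wit}
\DeclareMathOperator{\pow}{pow}

\title{Exact differential elimination in polynomial size\\
with applications to identifiability, observability, and invariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a generic trajectory of a polynomial dynamical model with $n$ states, the first $n$ derivatives of the outputs carry all the information needed for elimination.
At special initial states, exponentially many derivatives may be required.
We prove that $n$ derivatives suffice at every state if they are evaluated at a suitable infinitesimally close point.
This yields a polynomial-time algorithm that describes the exact input-output behavior of a model, singular trajectories included, by a formula over the reals with five quantifier blocks.
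We then show that the existential theory of the reals does not become harder when it is extended by sign conditions on germs of solutions of polynomial ODEs.
As a consequence, we determine the complexity of several basic problems for polynomial systems.
Observability, identifiability with prescribed initial conditions, the Lie algebra rank condition, and invariance of semialgebraic sets are all complete for the universal theory of the reals.
Zero testing for solutions of polynomial initial value problems belongs to $\exists\R\cap\forall\R$.
\end{abstract}

\section{Introduction}

\subsection{Overview}

Many questions about a state-space model
\begin{equation}\label{eq:model}
  \Sigma\colon\qquad \bx' = \bff(\bx,\bu),\qquad \by = \bg(\bx,\bu)
\end{equation}
with states $\bx=(x_1,\ldots,x_n)$, inputs $\bu$, and outputs $\by$ are answered in two stages.
One first differentiates the outputs in order to obtain an algebraic problem, and then solves that problem.

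For generic trajectories, the first stage is cheap because $n$ differentiations are enough.
This fact underlies the polynomial-time test for local identifiability of Sedoglavic~\cite{Sedoglavic} and the global test of Hong, Ovchinnikov, Pogudin, and Yap~\cite{HOPY}.
It also bounds the number of steps in the projection-based elimination of Dong, Goodbrake, Harrington, and Pogudin~\cite{DGHP}, which is our starting point.

Genericity is a real restriction.
Experiments often start from a prescribed state, such as an empty compartment, and conclusions drawn from input-output equations may then be wrong~\cite{SAD}.
Observability, accessibility, and invariance are statements about all states, so the special ones cannot be ignored.
At such states no polynomial number of derivatives is enough.
For instance, in the quadratic model
\[
  x_1'=1,\quad x_2'=x_1^2,\quad\ldots,\quad x_n'=x_{n-1}^2,\qquad y=x_n
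\]
started at the origin, the first nonzero derivative of $y$ has order $2^n-1$.
It is therefore natural to ask whether exact questions about differential equations are harder than questions about algebraic equations.
We show that, for the questions listed above, they are not.
\begin{enumerate}
  \item \textbf{Elimination.}
  We characterize vanishing of an output to order $M$, at an arbitrary state, by a square algebraic system and size conditions that involve at most $n$ Lie derivatives (Theorem~\ref{thm:witness}).
  The number $M$ occurs only as an exponent, so it may be exponentially large.
  We deduce an exact description of the input-output behavior that can be computed in polynomial time (Theorem~\ref{thm:io}).

  \item \textbf{Complexity.}
  We remove the differential equations, in polynomial time, from any existential sentence about germs of trajectories (Theorem~\ref{thm:sentences}).
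  It follows that identifiability, observability, the Lie algebra rank condition, and invariance are each exactly as hard as deciding that a polynomial has no real zero (Theorem~\ref{thm:complete}).
\end{enumerate}

\subsection{Elimination}

Exact elimination of the states, with inequations accounting for the singular cases, goes back to Diop~\cite{Diop}.
The general bounds available for it are large.
Grigoriev's quantifier elimination~\cite{Grigoriev} takes triply exponential time, and the bound of Ovchinnikov, Pogudin, and Vo~\cite{OPV} on the number of differentiations is doubly exponential.
For a single vector field, Novikov and Yakovenko~\cite{NY} proved a doubly exponential bound on the length of the chain of ideals generated by Lie derivatives.
Gabrielov~\cite{Gab99} proved a singly exponential bound on the order of vanishing along a trajectory (see also~\cite{Bin14}).
By the example above, any approach that lists the derivatives at the given state produces exponentially long formulas.

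We keep the number of derivatives at $n$ and move the state instead.

\begin{example}\label{ex:toy}
Consider two models started at the origin:
\[
  \Sigma_1\colon\ x_1'=1,\ x_2'=x_1^d,\ y=x_2,
  \qquad\qquad
  \Sigma_2\colon\ x_1'=x_1,\ x_2'=x_1^d,\ y=x_2 .
\]
Their outputs are $t^{d+1}/(d+1)$ and $0$, so the derivatives at the origin agree up to order $d$.
Take $M\geqslant d+1$, a small parameter $s$, and generic constants $c_0,c_1$.
In both models, the equations $y=s^Mc_0$ and $sy'=s^Mc_1$ hold at the state
\[
  z_1=(c_1s^{M-1})^{1/d},\qquad z_2=c_0s^M,
\]
which is within $O(s)$ of the origin.
At this state, the order of $s^2y''$ in $s$ equals $M+1-\frac{M-1}{d}$ for $\Sigma_1$ and $M+1$ for $\Sigma_2$.
Thus $s^2y''=O(s^M)$ holds only for $M=d+1$ in $\Sigma_1$, and for every $M$ in $\Sigma_2$.
The second derivative at the perturbed state detects the order of vanishing at the origin.
\end{example}

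We call such a perturbed state a \emph{witness}.
Witnesses exist by Krull's principal ideal theorem, applied to an algebra of Rees type generated by the rescaled Lie derivatives.
They certify vanishing because a derivation that does not decrease valuations keeps this property in algebraic extensions.

The closest earlier ideas are those of Gabrielov~\cite{Gab99} and Binyamini~\cite{Bin17}.
Gabrielov expresses the order of vanishing through Euler characteristics of Milnor fibers defined by the first Lie derivatives.
Binyamini bounds the degrees of solution sets by using limits of generically perturbed complete intersections.
In both works perturbation is a tool for obtaining bounds.
Here it gives a certificate of polynomial size.

\subsection{Identifiability and related properties}

The standard exact procedures compute a chain of ideals of Lie derivatives until it stabilizes.
This is how invariance of semialgebraic sets~\cite{LZZ,GS} and accessibility at all points~\cite{SKB} are decided.
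The same method gives Clemente's doubly exponential zero test for solutions of polynomial ODEs~\cite{Clemente}.
Using Gabrielov's bound in place of the chain brings the length of the resulting formulas down to a single exponential.
We are not aware of an earlier polynomial-time reduction of any of these problems to real algebra.

A witness involves generic constants and a limit $s\to0$.
We remove the former by Koiran's technique of using several independent tuples~\cite{Koiran}, and the latter by repeated squaring, as in B\"urgisser and Cucker~\cite{BC}.
The point that needs care is that the unknown initial state may itself depend on $s$ and on the constants.
Proposition~\ref{prop:sound} is stated over a valued field for this reason.

The hardness statements in Theorem~\ref{thm:complete} are easy, since they already hold for trivial dynamics.
The content of that theorem is the matching upper bound.

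\subsection{Structure of the paper}

Section~\ref{sec:prelim} fixes the definitions and recalls the tools from real algebraic geometry.
The theorems are stated in Section~\ref{sec:main}.
Section~\ref{sec:witness} develops witnesses and applies them to elimination.
Section~\ref{sec:sentences} contains the reduction of sentences.
Identifiability and the other properties are treated in Section~\ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}

All fields have characteristic zero.
Polynomials in the input or output of an algorithm have integer coefficients and are given by division-free straight-line programs with constants $0,\pm1$.
The dense and the sparse encodings can be converted to this one in polynomial time.
We write $\bw^{(\leqslant n)}$ for $(\bw,\bw',\ldots,\bw^{(n)})$, and $\bw^{(\infty)}$ for the sequence of all derivatives of $\bw$.

\subsection{Models and identifiability}

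A \emph{model} is a system~\eqref{eq:model} in which $\bff$ and $\bg$ are tuples of elements of $\Z[\bx,\bu]$.
Unknown parameters are regarded as states with zero derivative.

\begin{definition}[Observability]
States $\ba,\hat\ba\in\R^n$ are \emph{indistinguishable}, written $\ba\sim\hat\ba$, if, for every input analytic near $t=0$, the solutions with $\bx(0)=\ba$ and $\bx(0)=\hat\ba$ have the same output near $t=0$.
The model is \emph{observable} if $\ba\sim\hat\ba$ implies $\ba=\hat\ba$.
\end{definition}

\begin{definition}[Identifiability with prescribed initial conditions]\label{def:ident}
Let $P\subset\R^\ell$ be a semialgebraic set of admissible values of the unknowns $\bmu$.
Let a polynomial map $\iota\colon\R^\ell\to\R^n$ give the initial state, including the parameters, as a function of $\bmu$.
Let $h\in\Z[\bmu]$.

A point $\bmu\in P$ is \emph{ambiguous} if there is $\hat\bmu\in P$ with $\iota(\bmu)\sim\iota(\hat\bmu)$ and $h(\bmu)\neq h(\hat\bmu)$.
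The function $h$ is \emph{everywhere identifiable} if no point is ambiguous.
It is \emph{structurally identifiable} if the ambiguous points form a set of measure zero in $\R^\ell$.
\end{definition}

\begin{definition}[Generic time]
Let $\bw$ be a tuple of real analytic functions on an open interval.
A time $t_0$ is \emph{generic for $\bw$} if every function in the ring $\Q[\bw^{(\infty)}]$ that vanishes at $t_0$ vanishes identically.
\end{definition}

This ring is countable, so all but countably many times are generic.
No genericity is required of the functions $\bw$ themselves.

\subsection{Orders and witnesses}

Let $(K,\delta)$ be a differential field, let $\bff\in K[\bx]^n$ and $g\in K[\bx]$.
Denote by $D$ the derivation of $K[\bx]$ that extends $\delta$ and satisfies $Dx_i=f_i$.
For $\ba\in K^n$ we set
\[
  \ord_\ba g:=\min\{j\geqslant0\mid (D^jg)(\ba)\neq0\}\in\Z_{\geqslant0}\cup\{\infty\}.
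\]

\begin{definition}[Witness]\label{def:witness}
Let $(E,v)$ be a valued field containing $K$, with $v$ trivial on $K$.
Let $s,\varepsilon\in E$, and let $\ba$, $\bb=(b_1,\ldots,b_n)$, and $\bc=(c_0,\ldots,c_{n-1})$ belong to $E^n$.
A point $\bz\in E^n$ is a \emph{witness for} $(\ba,\bb,\bc,s,\varepsilon)$ if there is a set $I\subset\{1,\ldots,n\}$ such that, with $r:=n-|I|$,
\begin{align}
  z_i&=a_i+sb_i\quad(i\in I), & s^j(D^jg)(\bz)&=\varepsilon c_j\quad(0\leqslant j<r),\label{eq:W1}\\
  v(z_i-a_i)&\geqslant v(s)\quad(1\leqslant i\leqslant n), & v\bigl(s^r(D^rg)(\bz)\bigr)&\geqslant v(\varepsilon).\label{eq:W2}
\end{align}
\end{definition}

\subsection{Formulas over the reals}

An \emph{ordinary formula} is a first-order formula over $\R$ whose atoms are $p\vartriangleright0$, where $p$ is a polynomial and ${\vartriangleright}\in\{<,=,>\}$.
Semialgebraic sets in the input are given by quantifier-free ordinary formulas.
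The class $\exists\R$ consists of the problems that reduce in polynomial time to the truth of existential ordinary sentences, and $\forall\R$ consists of their complements.
Straight-line programs do not enlarge these classes, since one may add a variable for each gate.
Deciding whether one polynomial has a real zero is $\exists\R$-complete, and $\mathsf{NP}\subset\exists\R\subset\mathsf{PSPACE}$; see~\cite{Canny,SCM}.

\begin{definition}[ODE formula]
Let $\bff\in\Z[\bx]^n$ and $g\in\Z[\bx]$.
For $\ba\in\R^n$, let $\bx(t)$ be the solution of $\bx'=\bff(\bx)$ with $\bx(0)=\ba$.
The \emph{trajectory atom} $[\bff;g](\ba)\vartriangleright0$ states that $g(\bx(t))\vartriangleright0$ for all sufficiently small $t>0$.

An \emph{ODE formula} is a first-order formula built from ordinary atoms and trajectory atoms.
The argument $\ba$ of a trajectory atom may be any tuple of polynomials in the variables of the formula.
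Different atoms may use different $n$, $\bff$, and $g$.
\end{definition}

Since $g(\bx(t))$ is analytic, exactly one of the three relations $<,=,>$ holds.

\begin{theorem}[Effective quantifier elimination, {\cite[Theorem~14.16]{BPR}}]\label{thm:qe}
For every $k$ there is a polynomial $\pi_k\in\Z[L]$ with the following property.
Every prenex ordinary formula of length $L$ with at most $k$ quantifier blocks is equivalent to a quantifier-free formula whose polynomials have degrees less than $2^{\pi_k(L)}$ and integer coefficients of absolute value less than $2^{2^{\pi_k(L)}}$.
\end{theorem}

Our algorithms use only these bounds and never perform the elimination.
We write $\forall^\infty p$ for ``for all sufficiently large $p$''.
The next two lemmas are standard (cf.~\cite{Koiran,BC}).

\begin{lemma}[Large numbers]\label{lem:large}
Fix $k$.
Given a prenex ordinary formula $\varphi(p_1,\ldots,p_m)$ with at most $k$ blocks, one can compute in polynomial time a straight-line program for a point $\bp^*\in\Z^m$ such that
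\begin{enumerate}
  \item the truth value of $\varphi$ is constant in a neighborhood of $\bp^*$;
  \item $\forall^\infty p_1\cdots\forall^\infty p_m\ \bigl(\varphi(\bp)\Leftrightarrow\varphi(\bp^*)\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be the length of $\varphi$.
Put $e:=\pi_k(L)+1$, $T:=2^{2^e}$, and $p_i^*:=T^{2^{(i-1)e}}$.
These numbers are obtained from $2$ by $me$ squarings.

Consider a nonzero polynomial in the quantifier-free formula given by Theorem~\ref{thm:qe}.
At $\bp^*$, its monomials become distinct powers of $T$, ordered lexicographically with $p_m$ most significant.
Its coefficients are integers of absolute value at most $T-1$.
Hence its value at $\bp^*$ is nonzero and has the sign of the lexicographically leading coefficient.
The polynomial has this same sign under the prefix $\forall^\infty p_1\cdots\forall^\infty p_m$.
Both assertions follow.
\end{proof}

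\begin{lemma}[Independent tuples]\label{lem:tuples}
Let $\bq_0,\ldots,\bq_k$ be tuples of real numbers whose coordinates, taken together, are algebraically independent over $\Q$.
If a field $F\subset\R$ has transcendence degree at most $k$ over $\Q$, then some $\bq_l$ is algebraically independent over $F$.
\end{lemma}

\begin{proof}
Let $m$ be the total number of coordinates.
If every $\bq_l$ were dependent over $F$, then $F(\bq_0,\ldots,\bq_k)$ would have transcendence degree at most $k+m-(k+1)<m$ over $\Q$.
\end{proof}

Finally, $\R\langle s\rangle$ denotes the field of germs at $0^+$ of real semialgebraic functions of $s$.
It is the real closed field of algebraic Puiseux series~\cite[Chapters~2 and~3]{BPR}, so $\C\langle s\rangle:=\R\langle s\rangle[\sqrt{-1}]$ is algebraically closed.
We give these fields the valuation $v$ equal to the order in $s$, and we use two facts.
\begin{itemize}
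  \item An ordinary formula with real parameters holds for all sufficiently small real $s>0$ if and only if it holds in $\R\langle s\rangle$ at the germ $s$.
  \item We have $v(\alpha)\geqslant v(\beta)$ if and only if $|\alpha|\leqslant B|\beta|$ for some real $B>0$.
\end{itemize}

\section{Main theoretical results}\label{sec:main}

\subsection{Exact elimination}

\begin{theorem}[Order of vanishing $\Longleftrightarrow$ Witness]\label{thm:witness}
Let $K$ be a differential field, and let $\bff\in K[\bx]^n$, $g\in K[\bx]$, $\ba\in K^n$, and $M\in\Z_{\geqslant0}$.
Let $\bb,\bc,s$ be indeterminates over $K$.
Let $\Omega$ be an algebraically closed valued field extending $K(\bb,\bc)(s)$ with its $s$-adic valuation.
Then $\ord_\ba g\geqslant M$ if and only if there is a witness $\bz\in\Omega^n$ for $(\ba,\bb,\bc,s,s^M)$.
\end{theorem}

\begin{theorem}[Model $\Longrightarrow$ Exact input-output behavior]\label{thm:io}
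Given a model~\eqref{eq:model} with $n$ states, one can compute in polynomial time a prenex ordinary formula $\Theta$ with five quantifier blocks and the following property.
Let $\bu,\by$ be arbitrary real analytic functions on an open interval, let $t_0$ be generic for $(\bu,\by)$, and let $\ba\in\R^n$.
Then
\[
  \Theta\bigl(\ba,\ \bu^{(\leqslant n)}(t_0),\ \by^{(\leqslant n)}(t_0)\bigr)
\]
holds if and only if the solution with input $\bu$ and $\bx(t_0)=\ba$ has output $\by$ near $t_0$.
\end{theorem}

Thus the formula $\exists\ba\,\Theta$ recognizes, at any generic time, precisely the signals that the model can produce near that time.
Input-output equations of order $n$ do not have this property.
For example, in the model $x'=1$, $y=x^d$, the function $y=0$ is not an output, although it satisfies all input-output relations of order less than $d$.

\subsection{Deciding properties of models}

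\begin{theorem}[ODE formulas $\Longrightarrow$ Ordinary formulas]\label{thm:sentences}
\leavevmode
\begin{enumerate}
  \item Algorithm~\ref{alg:main} transforms an existential ODE sentence into an equivalent existential ordinary sentence in polynomial time.
  In particular, deciding existential ODE sentences is $\exists\R$-complete.
  \item A prenex ODE formula with $k$ quantifier blocks can be transformed in polynomial time into an equivalent prenex ordinary formula with at most $k+5$ blocks.
\end{enumerate}
\end{theorem}

\begin{theorem}[Complexity of structural properties]\label{thm:complete}
Each of the following problems is $\forall\R$-complete.
\begin{enumerate}
  \item Given a model, decide whether it is observable.
  \item Given a model and $P,\iota,h$ as in Definition~\ref{def:ident}, decide whether $h$ is everywhere identifiable.
  \item Given the same data, decide whether $h$ is structurally identifiable.
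  \item Given polynomial vector fields on $\R^n$, decide whether the Lie algebra they generate has rank $n$ at every point.
  \item Given $\bff\in\Z[\bx]^n$ and a semialgebraic set $S\subset\R^n$, decide whether every solution of $\bx'=\bff(\bx)$ that starts in $S$ remains in $S$ at all positive times at which it is defined.
\end{enumerate}
Moreover, the following problems belong to $\exists\R\cap\forall\R$.
\begin{enumerate}[resume]
  \item Given a model and $\ba,\hat\ba\in\Q^n$, decide whether $\ba\sim\hat\ba$.
  \item Given $\bff$, $g$, $\ba\in\Q^n$, and ${\vartriangleright}\in\{<,=,>\}$, decide whether $[\bff;g](\ba)\vartriangleright0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The recent preprints~\cite{Meiburg,OpenAI} place $\exists\R$ in the counting hierarchy.
Together with Theorem~\ref{thm:complete}, this puts all seven problems in that hierarchy.
Our proofs do not use these preprints.
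\end{remark}

\begin{remark}[Rational and complex models]
The upper bounds extend to models $\bx'=\mathbf F(\bx,\bu)/Q(\bx)$, $\by=\mathbf G(\bx,\bu)/Q(\bx)$ on the set $Q\neq0$.
One adds a state $w$ with $w'=-w^3\,\nabla Q\cdot\mathbf F$, replaces $1/Q$ by $w$, and imposes $wQ=1$ on the initial state.
The upper bounds also extend to complex states and parameters, by separating real and imaginary parts.
\end{remark}

\begin{remark}[Scope]
The hardness results concern real parameters.
They do not determine the complexity of identifiability over $\C$ with generic initial conditions, which is the notion studied in~\cite{DGHP}.
The theorems also do not cover general differential-algebraic systems, in which the inputs would be unknowns to be solved for.
Finally, the reductions use very large constants, and we make no claim about their practical performance.
\end{remark}

\section{Witness-based elimination}\label{sec:witness}

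\subsection{A witness forces vanishing}

A derivation $\partial$ of a valued field is \emph{monotone} on a subfield $F$ if $v(\partial\alpha)\geqslant v(\alpha)$ for all $\alpha\in F$.
We do not require $\partial F\subset F$.
The following lemma is known in the theory of valued differential fields (cf.~\cite[Chapter~6]{ADH}).
We give a direct proof of the version we need.

\begin{lemma}\label{lem:monotone}
Let $(E,v)$ be a valued field with $v$ trivial on $\Q$, and let $\partial$ be a derivation of $E$.
If $E$ is algebraic over a subfield $F$ and $\partial$ is monotone on $F$, then $\partial$ is monotone on $E$.
\end{lemma}

\begin{proof}
After extending $v$ and $\partial$, we may assume that $E$ is algebraically closed.
We prove $v(\partial z)\geqslant v(z)$ by induction on the degree $d$ of $z$ over $F$.
The case $d=1$ is the hypothesis.

Let $d>1$, and let $P$ be the monic minimal polynomial of $z$.
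Write its derivative with respect to the variable as $P_X(X)=d\prod_{i=1}^{d-1}(X-w_i)$.
Choose $w\in\{0,w_1,\ldots,w_{d-1}\}$ maximizing $v(z-w)$, and set $y:=z-w$.
Since $[F(w):F]<d$, we have $y\neq0$, and $\partial$ is monotone on $F(w)$ by the induction hypothesis.

Expand $P(w+Y)=\sum_k p_kY^k$ with $p_k\in F(w)$, and put $\gamma:=\min_{k\geqslant1}v(p_ky^k)$.
The equality $\sum_kp_ky^k=0$ gives $v(p_0)\geqslant\gamma$.
Applying $\partial$ to this equality, we obtain
\begin{equation}\label{eq:mon1}
  v\bigl(P_X(z)\,\partial y\bigr)=v\Bigl(\sum_k(\partial p_k)y^k\Bigr)\geqslant\gamma .
\end{equation}
Next, consider the following identity of polynomials in $T$:
\[
  \sum_{k\geqslant1}kp_ky^{k-1}T^{k-1}=P_X(w+yT)=d\prod_{i=1}^{d-1}\bigl(yT+(w-w_i)\bigr).
\]
The choice of $w$ gives $v(y)\geqslant v(z-w_i)$, and $w-w_i=(z-w_i)-y$.
So both coefficients of the $i$-th factor have valuation at least $v(z-w_i)$.
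Hence every coefficient of the product has valuation at least $\sum_iv(z-w_i)=v(P_X(z))$.
Comparing with the left-hand side, we get $\gamma-v(y)\geqslant v(P_X(z))$.
Together with~\eqref{eq:mon1}, this yields $v(\partial y)\geqslant v(y)$.

Since $0$ was a candidate for $w$, we have $v(y)\geqslant v(z)$, and therefore $v(w)\geqslant v(z)$.
Thus $v(\partial z)\geqslant\min(v(\partial y),v(\partial w))\geqslant v(z)$.
\end{proof}

\begin{proposition}\label{prop:sound}
In the setting of Definition~\ref{def:witness}, let $F$ be a field with $K\subset F\subset E$ to which $\delta$ extends as a monotone derivation $F\to F$.
Assume that
\begin{itemize}
  \item $s\in F\setminus\{0\}$, $\delta s=0$, and $v(s)>0$;
  \item $\ba\in F^n$ and $v(a_i)\geqslant0$ for all $i$;
  \item the coordinates of $\bb$ and $\bc$ have nonnegative valuations, and their residues are algebraically independent over the residue field of $F$.
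\end{itemize}
If there is a witness $\bz\in E^n$ for $(\ba,\bb,\bc,s,s^M)$, then $v\bigl((D^jg)(\ba)\bigr)>0$ for all $0\leqslant j<M$.
\end{proposition}

\begin{proof}
Let $\be$ be the $n$-tuple formed by $b_i$ for $i\in I$ and $c_j$ for $j<r$.
By the assumption on residues,
\begin{equation}\label{eq:gauss}
  v\Bigl(\sum_{\mathbf k}\alpha_{\mathbf k}\be^{\mathbf k}\Bigr)=\min_{\mathbf k}v(\alpha_{\mathbf k})
  \qquad\text{for all finite families }\alpha_{\mathbf k}\in F.
\end{equation}
In particular, $\be$ is algebraically independent over $F$.
By~\eqref{eq:W1}, its coordinates belong to $F[\bz]$.
Hence $\bz$ is algebraically independent over $F$, and $F(\bz)$ is algebraic over $F(\be)$.

We can therefore extend $\delta$ to a derivation $\widetilde D$ of $F(\bz)$ by setting $\widetilde Dz_i:=f_i(\bz)$.
Then $\widetilde D(p(\bz))=(Dp)(\bz)$ for every $p\in K[\bx]$.
Put $\partial:=s\widetilde D$.
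Equations~\eqref{eq:W1} give
\[
  \partial b_i=f_i(\bz)-\delta a_i\quad(i\in I),
  \qquad
  \partial c_j=s^{j+1-M}(D^{j+1}g)(\bz)\quad(j<r).
\]
The coordinates of $\bz$ have nonnegative valuations by~\eqref{eq:W2}, so $v(\partial b_i)\geqslant0$.
For $j<r-1$ we have $\partial c_j=c_{j+1}$.
For $j=r-1$, the inequality $v(\partial c_j)\geqslant0$ is the last condition in~\eqref{eq:W2}.
Thus $\partial$ maps each coordinate of $\be$ into the valuation ring.

By~\eqref{eq:gauss} and the Leibniz rule, $v(\partial p)\geqslant v(p)$ for all $p\in F[\be]$.
Taking logarithmic derivatives of quotients shows that $\partial$ is monotone on $F(\be)$.
By Lemma~\ref{lem:monotone}, it is monotone on $F(\bz)$.

We have $v(g(\bz))\geqslant Mv(s)$, by~\eqref{eq:W1} if $r>0$ and by~\eqref{eq:W2} if $r=0$.
Consequently
\[
  v\bigl(s^j(D^jg)(\bz)\bigr)=v\bigl(\partial^j(g(\bz))\bigr)\geqslant Mv(s)\qquad\text{for all }j\geqslant0 .
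\]
For $j<M$ this gives $v((D^jg)(\bz))>0$.
The conclusion follows because $\bz$ and $\ba$ have the same residue.
\end{proof}

\subsection{Constructing a witness}

\begin{proof}[Proof of Theorem~\ref{thm:witness}]
Suppose that a witness exists.
We apply Proposition~\ref{prop:sound} with $E=\Omega$ and $F=K(s)$, where $\delta s=0$.
This derivation is monotone because it acts on the coefficients of polynomials in $s$.
For $j<M$, the element $(D^jg)(\ba)$ belongs to $K$ and has positive valuation, so it is zero.

Conversely, assume that $\ord_\ba g\geqslant M$.
Extend $D$ to $K(\bx,s)$ by $Ds=0$, and put $\partial:=sD$.
Define
\[
  X_i:=\frac{x_i-a_i}{s},\qquad Y_j:=s^{j-M}D^jg,\qquad
  \mathcal R:=K[s,X_1,\ldots,X_n,Y_0,\ldots,Y_{M-1}]\subset K[\bx,s,s^{-1}].
\]
The ring $\mathcal R$ contains $K[\bx]$, and hence it also contains $Y_j$ for $j\geqslant M$.
It is stable under $\partial$, because $\partial K\subset sK$, $\partial X_i=f_i-\delta a_i$, and $\partial Y_j=Y_{j+1}$.

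\emph{A stable prime of height one.}
Since $\ord_\ba g\geqslant M$, the substitution $\bx=\ba$ sends $X_1,\ldots,X_n$ and $Y_0,\ldots,Y_{M-1}$ to zero.
It therefore maps $\mathcal R$ onto $K[s]$, so $s$ is not a unit of $\mathcal R$.
Let $\mathfrak q$ be a prime ideal minimal over $s\mathcal R$.
By Krull's principal ideal theorem, $\mathfrak q$ has height one.
The ring $\mathcal R$ is a finitely generated $K$-domain with fraction field $K(\bx,s)$.
Hence the fraction field $\kappa$ of $\mathcal R/\mathfrak q$ has transcendence degree $n$ over $K$.

The ideal $\mathfrak q$ is stable under $\partial$.
Indeed, let $p\in\mathfrak q$.
Then $p^k\in s\mathcal R_{\mathfrak q}$ for some $k\geqslant1$, and the ideal $s\mathcal R_{\mathfrak q}$ is stable because $\partial s=0$.
Since $\partial^k(p^k)\equiv k!\,(\partial p)^k\pmod p$, we get $\partial p\in\mathfrak q$.
So $\partial$ induces a derivation of $\kappa$.
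This derivation vanishes on $K$, because $s\in\mathfrak q$.

\emph{A transcendence basis of $\kappa$.}
We denote images in $\kappa$ by bars.
Let $r\leqslant n$ be the least index such that $\overline Y_r$ is algebraic over $\kappa_0:=K(\overline Y_0,\ldots,\overline Y_{r-1})$.
Let $\kappa_1$ be the algebraic closure of $\kappa_0$ in $\kappa$.
We have $\partial\kappa_0\subset\kappa_1$, and differentiating minimal polynomials gives $\partial\kappa_1\subset\kappa_1$.
Thus all $\overline Y_j$ belong to $\kappa_1$, so $\kappa$ is algebraic over $\kappa_0(\overline X_1,\ldots,\overline X_n)$.
We can therefore choose a set $I$ of cardinality $n-r$ such that the tuple
\[
  \be:=\bigl((X_i)_{i\in I},\ Y_0,\ldots,Y_{r-1}\bigr)
\]
maps to a transcendence basis of $\kappa$ over $K$.

\emph{Embedding into $\Omega$.}
By Chevalley's extension theorem, there is a valuation ring $\mathcal O$ of $K(\bx,s)$ that contains $\mathcal R$ and whose maximal ideal meets $\mathcal R$ in $\mathfrak q$.
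Every nonzero polynomial over $K$, evaluated at $\be$, is a unit of $\mathcal O$, while $s$ lies in the maximal ideal.
It follows that $\be,s$ are algebraically independent over $K$, and that $\mathcal O$ induces the $s$-adic valuation on $K(\be)(s)$.
Comparing transcendence degrees, we see that $K(\bx,s)$ is algebraic over $K(\be,s)$.

The assignments $X_i\mapsto b_i$ for $i\in I$, $Y_j\mapsto c_j$ for $j<r$, and $s\mapsto s$ define a $K$-embedding of valued fields $K(\be,s)\to\Omega$.
All extensions of a valuation to an algebraic closure are conjugate~\cite[Section~3.2]{EP}.
Hence this embedding extends to an embedding of valued fields $K(\bx,s)\to\Omega$.
Let $\bz$ be the image of $\bx$.
Equations~\eqref{eq:W1} hold by construction.
Conditions~\eqref{eq:W2} hold because $X_1,\ldots,X_n$ and $Y_r$ belong to $\mathcal O$.
\end{proof}

\subsection{Witnesses over the reals}

\begin{notation}\label{not:wit}
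Let $\bff\in\Z[\bx,\bw]^n$ and $g\in\Z[\bx,\bw]$, where $\bw$ is a possibly empty tuple of differential indeterminates.
Let $G_j\in\Z[\bx,\bw^{(\leqslant j)}]$ be the $j$-th derivative of $g$ along $\bx'=\bff(\bx,\bw)$.

We write $\Wit_{\bff,g}(\ba,\bom,\bb,\bc,s,\varepsilon,B)$ for the statement that there exist $\bz\in\C^n$ and $I\subset\{1,\ldots,n\}$ such that, with $r=n-|I|$,
\begin{align*}
  z_i&=a_i+sb_i\quad(i\in I), & s^jG_j(\bz,\bom)&=\varepsilon c_j\quad(0\leqslant j<r),\\
  |z_i-a_i|^2&\leqslant B^2s^2\quad(1\leqslant i\leqslant n), & |s^rG_r(\bz,\bom)|^2&\leqslant B^2\varepsilon^2 .
\end{align*}
All arguments are real.
The tuple $\bom$ stands for the values of $\bw^{(\leqslant n)}$, and we omit it if $\bw$ is empty.
\end{notation}

\begin{lemma}\label{lem:size}
$\Wit_{\bff,g}$ can be written in polynomial time as an existential ordinary formula.
\end{lemma}

\begin{proof}
For $j=0,1,\ldots,n$ in turn, compute the $j$-th derivative of every gate in the programs for $\bff$ and $g$ by the Leibniz rule.
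For $j\geqslant1$, the $j$-th derivative of the input gate $x_i$ is the $(j-1)$-st derivative of the gate computing $f_i$, which is already available.
This gives a program of polynomial length for $G_0,\ldots,G_n$.

We represent complex numbers by pairs of real numbers.
We represent $I$ by variables $\eta_i$ subject to $\eta_i^2=\eta_i$ and $\eta_i(z_i-a_i-sb_i)=0$.
The conditions depending on $r$ become a disjunction of the $n+1$ cases $\sum_i\eta_i=n-r$.
\end{proof}

Let $L$ be the length of this formula.
We set $N_{\bff,g}:=2^{\pi_1(L)}$, which is a number with polynomially many binary digits.

\begin{proposition}\label{prop:real}
In Notation~\ref{not:wit}, let $\bw$ be real analytic, let $t_0$ be generic for $\bw$, and let $\ba\in\R^n$.
Put $\bom:=\bw^{(\leqslant n)}(t_0)$ and $K:=\Q(\ba,\bw^{(\infty)}(t_0))$.
Let $\nu$ be the order of vanishing at $t_0$ of $g(\bx(t),\bw(t))$, where $\bx'=\bff(\bx,\bw)$ and $\bx(t_0)=\ba$.
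For $M\in\Z_{\geqslant0}$, define
\[
  T_M:=\bigl\{(\bb,\bc)\in\R^{2n}\bigm| \exists B>0\ \exists s_0>0\ \forall s\in(0,s_0)\colon \Wit_{\bff,g}(\ba,\bom,\bb,\bc,s,s^M,B)\bigr\}.
\]
\begin{enumerate}
  \item If $(\bb,\bc)$ is algebraically independent over $K$, then $\nu\geqslant M$ if and only if $(\bb,\bc)\in T_M$.
  \item We have $\nu\geqslant M$ if and only if $T_M$ has nonempty interior.
  \item If $\nu\geqslant N_{\bff,g}$, then $\nu=\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
\begin{enumerate}
\item
Evaluation at $t_0$ is injective on $\Q[\bw^{(\infty)}]$.
Hence $\Q(\bw^{(\infty)}(t_0))$ has a derivation $\delta$ that sends $\bw^{(j)}(t_0)$ to $\bw^{(j+1)}(t_0)$.
Extend $\delta$ to $K$ in any way, which is possible in characteristic zero.

Regard $\bff$ and $g$ as polynomials over $K$ by substituting $\bw(t_0)$ for $\bw$.
Then $D^jg=G_j(\bx,\bw^{(\leqslant j)}(t_0))$ for all $j$, so $\nu=\ord_\ba g$.
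By the two facts about $\R\langle s\rangle$ recalled in Section~\ref{sec:prelim}, the condition $(\bb,\bc)\in T_M$ holds exactly when there is a witness for $(\ba,\bb,\bc,s,s^M)$ with coordinates in $\C\langle s\rangle$.
Now apply Theorem~\ref{thm:witness} with $\Omega=\C\langle s\rangle$.

\item
Since $K$ is countable, the tuples that are algebraically independent over $K$ are dense in $\R^{2n}$.
By the first part, $T_M$ contains all of them if $\nu\geqslant M$, and none of them otherwise.
It remains to note that $T_M$ is semialgebraic, and that a dense semialgebraic set has nonempty interior.

\item
Put $N:=N_{\bff,g}$.
Fix $(\bb,\bc)$ as in the first part, and fix a number $B$ showing that $(\bb,\bc)\in T_N$.
By Theorem~\ref{thm:qe}, the truth of $\Wit_{\bff,g}$ at $(s,\varepsilon)$ is then determined by the signs of finitely many real polynomials $p(s,\varepsilon)$ of degrees less than $N$.

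Let $M\geqslant N$.
The exponents $i+Mj$ with $0\leqslant i<N$ are distinct, and they are ordered in the same way as the pairs $(j,i)$ are ordered lexicographically.
So the sign of $p(s,s^M)$ for small $s>0$ does not depend on $M$.
Hence $(\bb,\bc)\in T_M$ for all $M\geqslant N$, and $\nu=\infty$ by the first part.\qedhere
\end{enumerate}
\end{proof}

The condition in the second part is expressed by a formula with the prefix
\begin{equation}\label{eq:prefix}
  \exists(\text{center and radius of a ball})\ \ \forall(\bb,\bc)\ \ \exists(B,s_0)\ \ \forall s\ \ \exists(\bz,I).
\end{equation}
Since $s^M$ is computed by repeated squaring, the length of this formula is polynomial in $\log(M+2)$ and the size of $\bff$ and $g$.
Formulas with the same prefix type and disjoint bound variables can be combined by $\wedge$ and $\vee$ without increasing the number of blocks.

\begin{proof}[Proof of Theorem~\ref{thm:io}]
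Put $\bw:=(\bu,\by)$.
For each output $y_i$, apply Proposition~\ref{prop:real} to $g:=g_i(\bx,\bu)-y_i$ with $M=N_{\bff,g}$.
By parts 2 and 3, the formula with prefix~\eqref{eq:prefix} holds if and only if the analytic function $g_i(\bx(t),\bu(t))-y_i(t)$ vanishes identically near $t_0$.
Let $\Theta$ be the conjunction of these formulas over all outputs.
\end{proof}

\section{Removing differential equations from sentences}\label{sec:sentences}

\subsection{Reducing signs to orders}

A witness certifies only a lower bound on the order of vanishing.
To certify that a function is nonzero, we guess its leading term and certify that the remainder has higher order.

For $\bbeta=(\beta_0,\ldots,\beta_{m-1})$, set
\[
  \pow(\tau,\bbeta):=\prod_{i<m}\bigl(1-\beta_i+\beta_i\tau^{2^i}\bigr),\qquad
  \langle\bbeta\rangle:=\sum_{i<m}2^i\beta_i .
\]
Then $\pow(\tau,\bbeta)=\tau^{\langle\bbeta\rangle}$ for $\bbeta\in\{0,1\}^m$.
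For $\bff\in\Z[\bx]^n$ and $g\in\Z[\bx]$, the \emph{order atom} $\Ord_{\bff,g}(\ba,\bbeta)$ states that $\bbeta\in\{0,1\}^m$ and $\ord_\ba g\geqslant\langle\bbeta\rangle+1$.

\begin{lemma}\label{lem:normal}
A quantifier-free ODE formula can be transformed in polynomial time into an equivalent existential formula whose quantifier-free part is built from polynomial equations and order atoms using only $\wedge$ and $\vee$.
\end{lemma}

\begin{proof}
Push the negations to the atoms, and remove them by trichotomy.
Replace the atoms with $<$ by atoms with $>$ by changing signs.

Consider a trajectory atom, and write $N_{\bff,g}=2^m$.
By Proposition~\ref{prop:real}(3) with empty $\bw$, the atom $[\bff;g](\ba)=0$ is equivalent to $\Ord_{\bff,g}(\ba,(1,\ldots,1))$, with $m$ ones.
For the same reason, $[\bff;g](\ba)>0$ holds if and only if
\[
  g(\bx(t))=\lambda t^{\nu}+O(t^{\nu+1})\qquad\text{for some }\lambda>0\text{ and }0\leqslant\nu<2^m .
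\]
Extend $\bff$ to a vector field $\hat\bff$ in the variables $(\bx,\tau,\lambda,\bbeta)$ by $\tau'=1$, $\lambda'=0$, and $\bbeta'=0$.
Put $\hat g:=g-\lambda\pow(\tau,\bbeta)$.
The displayed condition is equivalent to
\[
  \exists\lambda\,\exists\bbeta\colon\quad \lambda>0\ \wedge\ \Ord_{\hat\bff,\hat g}\bigl((\ba,0,\lambda,\bbeta),\bbeta\bigr).
\]
Finally, replace every inequality $p>0$ by $\exists w\colon pw^2=1$, and move the new quantifiers to the front.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sentences}, part 2]
Apply Lemma~\ref{lem:normal} to the quantifier-free part.
By Proposition~\ref{prop:real}(2), each order atom is equivalent to the equations $\beta_i^2=\beta_i$ together with a formula with prefix~\eqref{eq:prefix}, in which $s^M$ is computed as $s\pow(s,\bbeta)$.
The quantifiers introduced by Lemma~\ref{lem:normal} merge with the first block of~\eqref{eq:prefix}.
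Hence at most five blocks are added.
\end{proof}

\subsection{Algorithm for existential sentences}

\begin{algorithm}[Removing differential equations]\label{alg:main}
\leavevmode
\begin{description}[itemsep=0pt]
\item[Input] An existential ODE sentence.
\item[Output] An equivalent existential ordinary sentence.
\end{description}
\begin{enumerate}[label=\textbf{(Step~\arabic*)},leftmargin=*,align=left,itemsep=2pt]
  \item Using Lemma~\ref{lem:normal}, rewrite the input as $\exists\xi_1\cdots\exists\xi_k\ \Phi(\bm\xi)$, where $\Phi$ is built from equations and order atoms by $\wedge$ and $\vee$.

  \item Let $n$ be the largest dimension of a vector field in $\Phi$.
  Introduce new variables $s$, $B$, $S$, and tuples $\bq_0,\ldots,\bq_k$ of $2n$ new variables each.
  Put $\bq:=(\bq_0,\ldots,\bq_k)$.

  \item Form $\Phi^\sharp(\bm\xi,\bq,s,B)$ by replacing every order atom $\Ord_{\bff,g}(\ba,\bbeta)$ in $\Phi$ with
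  \begin{equation}\label{eq:replace}
    \bigwedge_i\beta_i^2=\beta_i\ \wedge\ \bigwedge_{l=0}^k\Wit_{\bff,g}\bigl(\ba,\bq_l,s,s\pow(s,\bbeta),B\bigr).
  \end{equation}
  Here an initial segment of $\bq_l$ of the appropriate length plays the role of $(\bb,\bc)$.

  \item Let $\Psi(\bq,B,S)$ be an existential prenex form of
  \[
    \exists s\,\exists\bm\xi\colon\quad sS=1\ \wedge\ \bigwedge_i\xi_i^2\leqslant B^2\ \wedge\ \Phi^\sharp(\bm\xi,\bq,s,B).
  \]

  \item Apply Lemma~\ref{lem:large} to $\Psi$, with the free variables ordered as $\bq,B,S$, to obtain a point $\bp^*$.
  Return $\Psi(\bp^*)$.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:limit}
Let $\bq$ be a tuple of real numbers that is algebraically independent over $\Q$.
Then $\exists\bm\xi\,\Phi(\bm\xi)$ holds if and only if $\forall^\infty B\ \forall^\infty S\ \Psi(\bq,B,S)$.
\end{lemma}

\begin{proof}
Assume that $\Phi$ is satisfiable.
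An order atom is a finite Boolean combination of polynomial equations over $\Q$.
So $\Phi$ defines a semialgebraic set over $\Q$, and this set contains a point $\bm\xi$ with real algebraic coordinates.
Every $\bq_l$ is algebraically independent over $\Q(\bm\xi)$.

Consider an order atom that holds at $\bm\xi$.
By Proposition~\ref{prop:real}(1), its replacement~\eqref{eq:replace} holds for some $B$, and hence for every larger $B$, at all sufficiently small $s>0$.
There are finitely many atoms, and $\Phi$ contains no negations.
Therefore $\forall^\infty B\ \forall^\infty S\ \Psi(\bq,B,S)$.

Conversely, fix a real $B$ such that $\Psi(\bq,B,S)$ holds for all sufficiently large $S$.
Then there is a point $\bm\xi\in\R\langle s\rangle^k$ such that $|\xi_i|\leqslant |B|$ for all $i$ and $\Phi^\sharp(\bm\xi,\bq,s,B)$ holds in $\R\langle s\rangle$.
Let $\overline{\bm\xi}\in\R^k$ be its residue, that is, its limit as $s\to0^+$.
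We will show that $\Phi(\overline{\bm\xi})$ holds.

Put $F:=\Q(s,\bm\xi)$, and let $\overline F\subset\R$ be its residue field.
The residue field of $\Q(s)$ is $\Q$.
As in~\eqref{eq:gauss}, elements of $F$ whose residues are algebraically independent over $\Q$ are algebraically independent over $\Q(s)$.
Hence $\overline F$ has transcendence degree at most $k$ over $\Q$.
By Lemma~\ref{lem:tuples}, some $\bq_l$ is algebraically independent over $\overline F$.

Every polynomial equation that holds at $\bm\xi$ also holds at $\overline{\bm\xi}$.
Now consider an order atom whose replacement~\eqref{eq:replace} holds at $\bm\xi$.
Then $\bbeta(\bm\xi)=\bbeta(\overline{\bm\xi})$ is a tuple of zeros and ones.
Put $M:=\langle\bbeta(\bm\xi)\rangle+1$.
The $l$-th conjunct of~\eqref{eq:replace} provides a witness for $(\ba(\bm\xi),\bq_l,s,s^M)$ with coordinates in $\C\langle s\rangle$.

We apply Proposition~\ref{prop:sound} with $K=\Q$, $E=\C\langle s\rangle$, and the zero derivation on $F$.
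It shows that $(D^jg)(\ba(\bm\xi))$ has positive valuation for all $j<M$.
Equivalently, $(D^jg)(\ba(\overline{\bm\xi}))=0$ for all $j<M$, so the order atom holds at $\overline{\bm\xi}$.
Since $\Phi$ contains no negations, $\Phi(\overline{\bm\xi})$ holds.
\end{proof}

\begin{proposition}[Proof of Theorem~\ref{thm:sentences}, part 1]
Algorithm~\ref{alg:main} is correct and runs in polynomial time.
\end{proposition}

\begin{proof}
The bound on the running time follows from Lemmas~\ref{lem:large}, \ref{lem:size}, and~\ref{lem:normal}.

By Lemma~\ref{lem:large}(2), we can choose the coordinates of $\bq$ one after another, each sufficiently large and transcendental over the field generated by the preceding ones, so that
\[
  \forall^\infty B\ \forall^\infty S\ \bigl(\Psi(\bq,B,S)\Leftrightarrow\Psi(\bp^*)\bigr).
\]
Lemma~\ref{lem:limit}, applied to this $\bq$, shows that $\Psi(\bp^*)$ is equivalent to the input sentence.
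\end{proof}

\section{Assessing identifiability and related properties}\label{sec:applications}

\subsection{Test inputs}

Indistinguishability quantifies over all inputs, whereas trajectory atoms have no inputs.
We close this gap by constructing finitely many polynomial inputs that suffice for all states.
The existence of universal analytic inputs is due to Sussmann~\cite{Sussmann}, and polynomial inputs of bounded degree were used by Gabrielov~\cite{Gab95} to bound the degree of nonholonomy.
What we need in addition is a construction that runs in polynomial time.

We call a state \emph{silent} if the output started from it vanishes near $t=0$ for every analytic input.

\begin{lemma}\label{lem:polyinput}
Consider a model with $n$ states and a state $\ba\in\R^n$.
Let $\bu$ be a polynomial input of degree at most $n$ such that $\bu^{(\leqslant n)}(0)$ is algebraically independent over $\Q(\ba)$.
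If the output started from $\ba$ vanishes for the input $\bu$, then $\ba$ is silent.
\end{lemma}

\begin{proof}
Choose an analytic input $\tilde\bu$ such that $\tilde\bu^{(\leqslant n)}(0)=\bu^{(\leqslant n)}(0)$ and the whole sequence $\tilde\bu^{(\infty)}(0)$ is algebraically independent over $\Q(\ba)$.
By algebraic independence, the time $0$ is generic both for $(\bu,\mathbf 0)$ and for $(\tilde\bu,\mathbf 0)$.
The formula $\Theta$ of Theorem~\ref{thm:io} receives the same arguments for these two pairs.
So the output also vanishes for the input $\tilde\bu$.

Each derivative of the output at $t=0$ is a polynomial over $\Q(\ba)$ in the derivatives of the input at $t=0$.
These polynomials vanish at $\tilde\bu^{(\infty)}(0)$, so they are zero.
Hence $\ba$ is silent.
\end{proof}

\begin{proposition}\label{prop:silent}
Given a model, one can compute in polynomial time quantifier-free ODE formulas defining the set of silent states and the relation $\sim$.
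\end{proposition}

\begin{proof}
Polynomial inputs of degree at most $n$ are generated by additional states $\bu_0,\ldots,\bu_n$, where $\bu=\bu_0$, $\bu_j'=\bu_{j+1}$ for $j<n$, and $\bu_n'=0$.
Hence there is a conjunction $\zeta(\ba,\bp)$ of trajectory atoms stating that the output started from $\ba$ vanishes for the polynomial input with $\bu^{(\leqslant n)}(0)=\bp$.
Consider the ODE formula
\[
  \chi(\bp_0,\ldots,\bp_n):=\ \forall\ba\,\forall\bp\ \Bigl(\bigwedge_{l=0}^n\zeta(\ba,\bp_l)\Rightarrow\zeta(\ba,\bp)\Bigr).
\]
By Lemma~\ref{lem:tuples} with $F=\Q(\ba)$ and by Lemma~\ref{lem:polyinput}, this formula holds whenever $(\bp_0,\ldots,\bp_n)$ is algebraically independent over $\Q$.
Such tuples are dense.

Convert $\chi$ into an ordinary formula with at most six blocks by Theorem~\ref{thm:sentences}(2).
Lemma~\ref{lem:large}(1) then provides an integer point $(\bp_0^*,\ldots,\bp_n^*)$ at which $\chi$ holds.
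If $\bigwedge_l\zeta(\ba,\bp_l^*)$ holds, then $\zeta(\ba,\bp)$ holds for all $\bp$, so $\ba$ is silent by Lemma~\ref{lem:polyinput}.
The converse is immediate.
Thus $\bigwedge_l\zeta(\ba,\bp_l^*)$ defines the silent states.

Finally, $\ba\sim\hat\ba$ holds if and only if $(\ba,\hat\ba)$ is silent for the model that consists of two copies of the original one, with a common input and with the difference of the two outputs as its output.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:complete}}

\begin{proof}[Proof of the upper bounds]
By Theorem~\ref{thm:sentences}(1), a problem belongs to $\forall\R$ if its negation can be expressed in polynomial time by an existential ODE sentence.
We use the formulas of Proposition~\ref{prop:silent} throughout.

\emph{Problems 1 and 2.}
A model is not observable if and only if $\exists\ba\,\exists\hat\ba\ (\ba\neq\hat\ba\wedge\ba\sim\hat\ba)$.
The ambiguous points are defined by the existential ODE formula
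\[
  \varphi(\bmu):=\ \exists\hat\bmu\colon\ \bmu\in P\ \wedge\ \hat\bmu\in P\ \wedge\ \iota(\bmu)\sim\iota(\hat\bmu)\ \wedge\ h(\bmu)\neq h(\hat\bmu).
\]
So $h$ fails to be everywhere identifiable if and only if $\exists\bmu\,\varphi(\bmu)$.

\emph{Problem 3.}
By Theorem~\ref{thm:sentences}(2), the set $A$ of ambiguous points is semialgebraic and defined over $\Q$.
Hence either $A$ has nonempty interior, or it lies in a hypersurface defined over $\Q$.
The function $h$ is structurally identifiable exactly in the second case.
Following~\cite{Koiran}, consider
\[
  \psi(\bq_0,\ldots,\bq_{\ell+1}):=\ \exists\bmu\ \exists\eta>0\colon\ \bigwedge_{l=0}^{\ell+1}\varphi(\bmu+\eta\bq_l),\qquad \bq_l\in\R^\ell .
\]
If $A$ has nonempty interior, then $\psi$ holds everywhere.

Suppose that $A$ lies in a hypersurface defined over $\Q$, and let $(\bq_0,\ldots,\bq_{\ell+1})$ be algebraically independent over $\Q$.
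For any $\bmu$ and $\eta>0$, Lemma~\ref{lem:tuples} gives a tuple $\bq_l$ that is algebraically independent over $\Q(\bmu,\eta)$.
Then $\bmu+\eta\bq_l$ is not on the hypersurface.
Thus $\psi$ fails on a dense set.

Theorem~\ref{thm:sentences}(2) and Lemma~\ref{lem:large}(1) provide an integer point $\bq^*$ near which the truth value of $\psi$ is constant.
The existential ODE sentence $\psi(\bq^*)$ holds if and only if $h$ is not structurally identifiable.

\emph{Problem 4.}
Let $V_1,\ldots,V_m$ be the vector fields.
Consider the model with states $(\bx,\bp)\in\R^{2n}$ given by
\[
  \bx'=\sum_iu_iV_i(\bx),\qquad
  \bp'=-\sum_iu_i\Bigl(\frac{\partial V_i}{\partial\bx}\Bigr)^{\!T}\bp,\qquad
  y_j=\bp\cdot V_j(\bx).
\]
For every polynomial vector field $V$, we have $(\bp\cdot V(\bx))'=\sum_iu_i\,\bp\cdot[V_i,V](\bx)$ along its solutions.
We claim that a state $(\ba,\bp)$ is silent if and only if $\bp$ annihilates the value at $\ba$ of every element of the Lie algebra.

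If $\bp$ annihilates all these values, then every derivative of the output vanishes at $t=0$, so the state is silent.
Conversely, let the state be silent.
By analyticity, the output for a polynomial input vanishes as long as the solution exists.
Piecewise constant inputs are $L^1$-limits of uniformly bounded polynomial inputs, so the output vanishes for them as well, at small times.
Apply the $i_1$-th unit input for time $t_1$, then the $i_2$-th for time $t_2$, and so on up to $t_k$.
Differentiating the final value of $y_j$ once in each of $t_1,\ldots,t_k$ at zero gives
\[
  \bp\cdot[V_{i_1},[\ldots,[V_{i_k},V_j]\ldots]](\ba)=0 .
\]
These brackets span the Lie algebra, which proves the claim.
Therefore the rank condition fails at some point if and only if there is a silent state $(\ba,\bp)$ with $\bp\neq0$.

\emph{Problem 5.}
Let the quantifier-free formula $\sigma(\ba)$ define $S$.
Let $\sigma^{\pm}(\ba)$ be obtained from it by replacing each atom $g(\ba)\vartriangleright0$ with $[\pm\bff;g](\ba)\vartriangleright0$.
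Then $\sigma^+$ and $\sigma^-$ state that the solution through $\ba$ lies in $S$ at all small positive times and at all small negative times, respectively.
By the criterion of Liu, Zhan, and Zhao~\cite{LZZ} (see also~\cite{GS}), the set $S$ fails to be invariant if and only if
\[
  \exists\ba\colon\quad\bigl(\sigma(\ba)\wedge\neg\sigma^+(\ba)\bigr)\ \vee\ \bigl(\neg\sigma(\ba)\wedge\sigma^-(\ba)\bigr).
\]
Indeed, each alternative exhibits a solution that leaves $S$.
Conversely, if a solution starts in $S$ and leaves it, let $t^*$ be the infimum of the positive times at which it is outside $S$.
Then the point $\ba=\bx(t^*)$ satisfies one of the two alternatives.

\emph{Problems 6 and 7.}
In each problem, one has to evaluate a quantifier-free ODE formula at a rational point.
This point is the unique solution of a linear system over $\Z$.
So both the property and its negation are expressed by existential ODE sentences.
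\end{proof}

\begin{proof}[Proof of the lower bounds]
Let $Q\in\Z[x_1,\ldots,x_n]$.
For each of Problems 1--5, we give an instance whose answer is positive if and only if $Q$ has no real zero.
\begin{itemize}
  \item \emph{Problem 1.}
  Take constant states $(\bx,w)$ and the output $(\bx,\,Q(\bx)w)$.

  \item \emph{Problems 2 and 3.}
  Take one constant state $w$ with output $w^2$, and unknowns $\mu_0,\ldots,\mu_n$.
  Set $\iota(\bmu)=h(\bmu)=\mu_0$ and
  \[
    P=\{\mu_0>0\}\cup\{\mu_0<0,\ Q(\mu_1,\ldots,\mu_n)=0\}.
  \]
  If $Q$ has a real zero, then every point with $\mu_0>0$ is ambiguous.
  Otherwise no point is ambiguous.

  \item \emph{Problem 4.}
  Take $V_i=Q\,\partial/\partial x_i$ for $1\leqslant i\leqslant n$.
  These fields span $\R^n$ wherever $Q\neq0$.
  At a zero of $Q$, they vanish together with all their brackets.

  \item \emph{Problem 5.}
  Take $\bx'=0$, $w'=1$, and $S=\{Q(\bx)=0,\ w=0\}$.
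  This set is invariant if and only if it is empty.\qedhere
\end{itemize}
\end{proof}

\end{document}
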